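\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\bfq}{\mathbf{q}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Conv}{\mathrm{Conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Kneser-Poulsen conjecture for large non-congruent balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gorbovickis proved the Kneser-Poulsen inequalities for congruent balls whose radius exceeds a threshold depending on both configurations of centers. We show that in $\bbE^3$ congruence is not needed: the inequalities for unions and intersections hold as soon as all the radii are large enough. In every dimension, for equal or nearly equal radii, we give an explicit threshold that does not depend on the number of balls, and another threshold that depends on only one of the two configurations.

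The proofs rest on two inequalities for the mean width. The first bounds its increase under an expansion from below, with the optimal exponent. The second compares convex hulls of non-congruent balls in $\bbE^3$. The method behind the second inequality also proves the Kneser-Poulsen conjecture in full on the two-dimensional sphere and in the hyperbolic plane.
\end{abstract}

\section{Introduction}
\subsection{Notation}
Throughout, $n\ge2$, and $\bfp=(\bfp_1,\dots,\bfp_N)$, $\bfq=(\bfq_1,\dots,\bfq_N)$ are configurations in $\bbE^n$. We call $\bfq$ an \emph{expansion} of $\bfp$ if all the numbers
$$
Q_{ij}=|\bfq_i-\bfq_j|^2-|\bfp_i-\bfp_j|^2
$$
are non-negative. In that case we put
$$
D=\max_{i,j}|\bfq_i-\bfq_j|,\qquad \eta=\max_{i,j}Q_{ij}.
$$
Thus $0\le\eta\le D^2$, and $\eta=0$ exactly when the configurations are congruent. We write $B_n(x,r)$ for a closed ball, $\delta_n$ for the volume of the unit ball, and $\sigma$ for the surface measure on $S^{n-1}$. The mean width of the convex hull of a compact set $K$ is normalized as
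$$
M_n[K]=\int_{S^{n-1}}\max_{x\in K}\ip xu\,d\sigma(u).
$$
The letters $c$ and $C$ denote positive constants that depend only on $n$.

\subsection{Kneser-Poulsen conjecture and earlier results}
The following conjecture goes back to Poulsen~\cite{Poulsen} and Kneser~\cite{Kneser} for unions of congruent balls; for intersections see~\cite{KleeWagon}.

\begin{conjecture}\label{KP}
For every expansion $\bfq$ of $\bfp$ in $\bbE^n$ and all $r_1,\dots,r_N>0$,
\begin{align}
\Vol_n\Big[\bigcup_i B_n(\bfp_i,r_i)\Big]&\le\Vol_n\Big[\bigcup_i B_n(\bfq_i,r_i)\Big],\label{union}\\
\Vol_n\Big[\bigcap_i B_n(\bfp_i,r_i)\Big]&\ge\Vol_n\Big[\bigcap_i B_n(\bfq_i,r_i)\Big].\label{inter}
\end{align}
\end{conjecture}

Csik\'os~\cite{Csikos98,Csikos01} proved it for continuous expansions. Bezdek and Connelly~\cite{BC} proved it whenever $\bfp$ can be moved to $\bfq$ by a piecewise analytic motion in $\bbE^{n+2}$ along which no distance decreases. This covers $n=2$ and $N\le n+3$. The latter bound was recently raised to $n+4$ by Wu and Peng~\cite{WP}, and to $n+5$ by Arman, Bondarenko, Prymak and Radchenko~\cite{ABPR}. The paper~\cite{ABPR} also treats expansions that factor through a configuration of spheres with a common point.

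Our starting point is a theorem that restricts neither the expansion nor the number of balls.

\begin{theorem}[Gorbovickis~\cite{Gor}]\label{GorTh}
For every expansion $\bfq$ of $\bfp$ in $\bbE^n$ there is $r_0=r_0(\bfp,\bfq)$ such that \eqref{union} and \eqref{inter} hold for $r_1=\dots=r_N\ge r_0$. They are strict if $\eta>0$.
\end{theorem}

It is deduced from the inequality $M_n[\bfp]\le M_n[\bfq]$ of Sudakov~\cite{Sudakov}, Alexander~\cite{Alexander}, and Capoyleas and Pach~\cite{CapPach}, which is shown in~\cite{Gor} to be strict for $\eta>0$.

\subsection{Main results}
In the first open dimension we remove the assumption that the radii are equal.

\begin{theorem}\label{main3}
For every expansion $\bfq$ of $\bfp$ in $\bbE^3$ there is $r_0$ such that \eqref{union} and \eqref{inter} hold for all $r_1,\dots,r_N\ge r_0$.
\end{theorem}

In all dimensions we make Theorem~\ref{GorTh} uniform in two ways.

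\begin{theorem}\label{mainn}
\textup{(a)} There is a constant $C_n$, independent of $N$, with the following property. If $\bfq$ is an expansion of $\bfp$ in $\bbE^n$ with $\eta>0$, then \eqref{union} and \eqref{inter} hold strictly whenever
$$
r_i\ge C_nD\Big(\frac{D^2}{\eta}\Big)^n\quad\text{and}\quad
|r_i-r_j|\le\frac{D}{C_n}\Big(\frac{\eta}{D^2}\Big)^n\quad\text{for all }i,j.
$$

\textup{(b)} For every configuration $\bfz$ in $\bbE^n$ there are $r_0,\delta>0$ with the following property. If $\bfq$ is an expansion of $\bfp$, and $\bfp=\bfz$ or $\bfq=\bfz$, then \eqref{union} and \eqref{inter} hold whenever $r_i\ge r_0$ and $|r_i-r_j|\le\delta$ for all $i,j$.
\end{theorem}

These results depend on the next two theorems about the mean width.

\begin{theorem}\label{stab}
If $\bfq$ is an expansion of $\bfp$ in $\bbE^n$ and $D>0$, then
$$
M_n[\bfq]-M_n[\bfp]\ge c\,D\,(\eta/D^2)^n .
$$
The exponent $n$ cannot be lowered.
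\end{theorem}

\begin{theorem}\label{balls}
If $\bfq$ is an expansion of $\bfp$ in $\bbE^3$, then for all $a_1,\dots,a_N\ge0$,
$$
M_3\Big[\bigcup_iB_3(\bfp_i,a_i)\Big]\le M_3\Big[\bigcup_iB_3(\bfq_i,a_i)\Big].
$$
\end{theorem}

The planar version of Theorem~\ref{balls} is due to Csik\'os and Horv\'ath~\cite{CsH}. Equality in Theorem~\ref{balls} can occur for non-congruent configurations, and most of the proof of Theorem~\ref{main3} deals with that case.

\begin{remark}
Strictness cannot be added to Theorem~\ref{main3}, since one ball may contain all the others. Nor can it be added to Theorem~\ref{mainn}(b). Indeed, let $\bfq$ be three distinct collinear points and fix a common radius. Obtain $\bfp$ by bending $\bfq$ at the middle point, so slightly that the middle ball still contains the intersection of the other two. Then \eqref{union} is an equality.
\end{remark}

\begin{remark}
We do not settle Conjecture~\ref{KP} for any $n\ge3$. We also do not know whether Theorems~\ref{main3} and~\ref{balls} hold for $n\ge4$, or whether $r_0$ can be bounded in terms of $n$ and $D$ alone. The thresholds in Theorems~\ref{main3} and~\ref{mainn}(b) come from compactness arguments and are not explicit.
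\end{remark}

\subsection{Kneser-Poulsen type theorems for arbitrary radii}
The identity that proves Theorem~\ref{balls} and its hyperbolic analog also give results in which the radii are unrestricted.

\begin{theorem}\label{surf}
Let finitely many disks of arbitrary radii on the sphere $S^2$, or in the hyperbolic plane $\bbH^2$, be rearranged so that no distance between centers decreases. Then the area of their union does not decrease, and the area of their intersection does not increase.
\end{theorem}

This was known for simply connected unions and for connected intersections on $S^2$~\cite{GorCentral}, and for intersections in $\bbH^2$~\cite{CsH}.

\begin{theorem}\label{fixed}
If $\bfq$ is an expansion of $\bfp$ in $\bbE^3$ and $|\bfp_i|=|\bfq_i|$ for all $i$, then \eqref{union} and \eqref{inter} hold for all radii.
\end{theorem}

\section{Sharp inequality for the mean width}\label{secstab}
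\subsection{The graph of an expansion}
Let $\bfq$ be an expansion of $\bfp$. Write points of $\bbR^n\times\bbR^n$ as $w=(x,y)$, and put
$$
\gamma_i=(\bfp_i,\bfq_i),\quad L=\Conv\{\gamma_1,\dots,\gamma_N\},\quad
Q(w)=|y|^2-|x|^2,\quad \Box=\Delta_y-\Delta_x .
$$
The bilinear form of $Q$ is also denoted by $Q$. We have $Q(\gamma_i-\gamma_j)=Q_{ij}$ and
\begin{equation}\label{polar}
2Q(\gamma_i-\gamma_j,\gamma_k-\gamma_l)=Q_{il}+Q_{jk}-Q_{ik}-Q_{jl}.
\end{equation}
A set of indices $I$, or the polytope $L_I=\Conv\{\gamma_i:i\in I\}$, is called \emph{tight} if $Q_{ij}=0$ for all $i,j\in I$, and \emph{slack} otherwise. By \eqref{polar}, $Q$ vanishes on all vectors parallel to a tight polytope. Hence a tight polytope has dimension at most $n$.

For real numbers $a_1,\dots,a_N$ let
\begin{equation}\label{psi}
\psi(w)=\max_i\,(a_i+\ip w{\gamma_i}),
\end{equation}
and let $I(w)$ be the set of indices attaining the maximum. The domains of linearity of $\psi$ and their faces form a polyhedral subdivision of $\bbR^{2n}$, which we call the \emph{diagram}. Near a point $w$ it is a translate of the normal fan of $L_{I(w)}$. Its faces of codimension one are called \emph{walls}. Across a wall $W$ the gradient of $\psi$ jumps from some $\gamma_i$ to some $\gamma_j$, and we call $W$ slack if $Q_{ij}>0$. In the sense of distributions,
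\begin{equation}\label{gdef}
g:=\Box\psi=\sum_{W}\frac{Q_{ij}}{|\gamma_i-\gamma_j|}\,\Vol_{2n-1}|_W .
\end{equation}
So $g$ is a non-negative measure carried by the slack walls.

\subsection{The lower bound}
\begin{proof}[Proof of Theorem~\ref{stab}]
We may assume that $D=1$ and $0<\eta\le1$. By John's theorem in the affine hull of $L$, we can translate $\bfp$ and $\bfq$ so that $E\subset L\subset2nE$, where $E$ is a possibly degenerate ellipsoid centered at $0$. Take $a_i=0$ in \eqref{psi}. Then $\psi\ge0$ is the support function of $L$.

We start with the usual Gaussian interpolation (cf.~\cite{Slepian}). Let $k_t$ be the centered Gaussian density with independent coordinates, of variance $3(1-t)$ in $x$ and $3t$ in $y$. Then $\partial_tk_t=\frac32\Box k_t$. As $t$ tends to $0$ and to $1$, the integral $\int\psi k_t$ tends to the same multiple of $M_n[\bfp]$ and of $M_n[\bfq]$, respectively. Since $k_t\ge(4\pi)^{-n}e^{-|w|^2/2}$ for $\frac13\le t\le\frac23$, we get
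\begin{equation}\label{gauss}
M_n[\bfq]-M_n[\bfp]=C\int_0^1\!\!\int k_t\,dg\,dt\ge c\int e^{-|w|^2/2}\,dg .
\end{equation}

Let $h=\kappa\eta$, where $\kappa=\kappa(n)\le1$ will be chosen below. Until then, the constants do not depend on $\kappa$. Put
$$
\phi(w)=\frac{\psi(w)}h+\frac{|w|^2}2,\qquad Z=\int e^{-\phi}\,dw .
$$
Regard $w$ as a random vector with density $e^{-\phi}/Z$, and let $\bar w=w-\Ex w$. The random vector $\gamma=\nabla\psi(w)$ is almost surely one of the $\gamma_i$. A prime will denote an independent copy.

Integration by parts gives $\Ex[f\nabla\phi]=\Ex[\nabla f]$ for the functions $f$ used below. As $\ip w{\nabla\phi}=\psi/h+|w|^2$, we obtain
$$
\Ex[\psi/h+|w|^2]=2n,\qquad \Ex[\psi\,(\psi/h+|w|^2)]=(2n+1)\,\Ex\psi .
$$
Hence $\Ex|w|^2\le2n$ and $\Ex\psi^2\le Ch^2$. In the same way,
$$
\Ex\nabla\phi=0,\qquad \Ex\,Q(\nabla\phi,\bar w)=0,\qquad
\Ex\,Q(\nabla\phi)=\frac1{hZ}\int e^{-\phi}\,dg,
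$$
where we used that $Q$ has trace zero. Therefore $\gamma-\Ex\gamma=h(\nabla\phi-\bar w)$, and
\begin{equation}\label{Tup}
T:=\tfrac12\Ex\,Q(\gamma-\gamma')=\Ex\,Q(\gamma-\Ex\gamma)\le\frac hZ\int e^{-\phi}\,dg+2nh^2 .
\end{equation}

To bound $T$ from below, choose $v=\gamma_i-\gamma_j$ with $Q(v)=\eta$, and let $f=\ip{\bar w}v/h$. Since $v\in4nE$, we have $|\ip wv|\le4n\psi(w)$, so $\Ex f^2\le C$. Also $\Ex f=0$ and $\Ex[f\gamma]=v-h\Ex[fw]$. As $|v|\le\sqrt2$, it follows that
$$
\eta-Ch\le Q(\Ex[f\gamma])=-\tfrac12\Ex\big[ff'\,Q(\gamma-\gamma')\big]\le C\sqrt{\eta T}.
$$
The last step uses the Cauchy-Schwarz inequality and $0\le Q(\gamma-\gamma')\le\eta$. Thus $T\ge c\eta$ for all small $\kappa$. In view of \eqref{Tup}, we can now fix $\kappa$ so small that
\begin{equation}\label{gZ}
\int e^{-|w|^2/2}\,dg\ge\int e^{-\phi}\,dg\ge Z .
\end{equation}

It remains to show that $Z\ge c\eta^n$. Let $e_1,\dots,e_{2n}$ be an orthonormal basis of axes of $E$, with semi-axes $b_j\in[0,\sqrt2]$. Put $m_j=\min(1,h/b_j)$. On the box $|\ip w{e_j}|\le m_j$ we have $\phi\le C$, so $Z\ge c\prod m_j$. By \eqref{polar} and $E\subset L-L$,
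$$
b_jb_k\,|Q(e_j,e_k)|\le\eta .
$$
The matrix $(Q(e_j,e_k))$ is orthogonal. Expanding its determinant, we find a permutation $\tau$ with $|Q(e_j,e_{\tau(j)})|\ge1/(2n)!$ for all $j$. Then $b_jb_{\tau(j)}\le C\eta$, and
$$
m_jm_{\tau(j)}=\min\Big(1,\frac h{b_j},\frac h{b_{\tau(j)}},\frac{h^2}{b_jb_{\tau(j)}}\Big)\ge c\eta .
$$
Multiplying over $j$ gives $\prod m_j\ge c\eta^n$. With \eqref{gauss} and \eqref{gZ}, this proves the inequality.

To see that the exponent is optimal, take a unit vector $e$ and an $(n-1)$-simplex in $e^\perp$ with $0$ in its relative interior. Let $\bfq$ consist of its vertices, $-e$ and $te$, for a small $t>0$. Obtain $\bfp$ by replacing $te$ with $-te$. Then $\eta=4t$, and $D$ stays bounded away from $0$ and $\infty$. The two support functions differ by at most $t$, and only within distance $O(t)$ of $e$. Hence $M_n[\bfq]-M_n[\bfp]=O(t^n)$.
\end{proof}

\begin{corollary}\label{edge}
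A slack polytope $L_I$ has a slack edge.
\end{corollary}
\begin{proof}
Apply \eqref{gZ} to the subconfigurations indexed by $I$. It shows that $g\ne0$, and for $a_i=0$ the walls are the normal cones of the edges.
\end{proof}

\section{Comparison of spherical means}\label{secmeans}
\subsection{The case of the sphere}
The next lemma is the inhomogeneous form of the mean value theorem of \'Asgeirsson~\cite{Asg} in $3+3$ variables. What matters for us is that the weight on the right is non-negative. This lets the lemma take the place of Gaussian interpolation in arguments of Slepian type~\cite{Slepian}.

\begin{lemma}\label{asg}
Let $f$ be a smooth function on $\bbR^3\times\bbR^3$, and let $u,v$ be independent and uniformly distributed on $S^2$. Then
\begin{equation}\label{asgeq}
\Ex f(0,v)-\Ex f(u,0)=\int_0^1t(1-t)\,\Ex\,(\Box f)\big((1-t)u,tv\big)\,dt .
\end{equation}
\end{lemma}
\begin{proof}
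Put $U(r,s)=rs\,\Ex f(ru,sv)$. The radial part of the Laplacian in $\bbR^3$ is $r^{-1}\partial_r^2\,r$. Hence $U_{ss}-U_{rr}=rs\,\Ex(\Box f)(ru,sv)$, and the integrand in \eqref{asgeq} is the derivative of $(U_r+U_s)(1-t,t)$. This function equals $\Ex f(u,0)$ at $t=0$ and $\Ex f(0,v)$ at $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{balls}]
Apply Lemma~\ref{asg} to mollifications of the function \eqref{psi}. By \eqref{gdef} we obtain, for all real $a_i$,
\begin{equation}\label{drift}
\int_{S^2}\psi(u,0)\,d\sigma(u)\le\int_{S^2}\psi(0,v)\,d\sigma(v).
\end{equation}
For $a_i\ge0$ the two sides are the mean widths in question.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed} and of Theorem~\ref{surf} for $S^2$]
Let $\bfq$ be an expansion of $\bfp$ in $\bbE^3$ with $|\bfp_i|=|\bfq_i|$. Then $Q(\gamma_i)=0$ and $Q(\gamma_i,\gamma_j)=-Q_{ij}/2\le0$. Let $\chi_1,\dots,\chi_N$ be smooth non-negative functions on $\bbR$, either all non-decreasing or all non-increasing. The function $f(w)=\prod_i\chi_i(\ip w{\gamma_i})$ satisfies
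$$
\Box f=\sum_{i\ne j}Q(\gamma_i,\gamma_j)\,\chi_i'\chi_j'\prod_{k\ne i,j}\chi_k\le0 .
$$
So by Lemma~\ref{asg},
$$
\int_{S^2}\prod_i\chi_i(\ip u{\bfq_i})\,d\sigma\le\int_{S^2}\prod_i\chi_i(\ip u{\bfp_i})\,d\sigma .
$$
By bounded convergence, $\chi_i$ may be the indicators of half-lines $[b_i,\infty)$, or the indicators of their complements. For unit vectors $\bfp_i,\bfq_i$, the first choice compares the intersections of spherical disks, and the second compares the complements of their unions. This proves Theorem~\ref{surf} for $S^2$.

In general, $\rho u\in B_3(\bfp_i,r_i)$ if and only if $\ip u{\bfp_i}\ge(\rho^2+|\bfp_i|^2-r_i^2)/2\rho$, and the threshold for $\bfq_i$ is the same. So \eqref{union} and \eqref{inter} hold for the areas of the sections by each sphere $\rho S^2$. Integration in $\rho$ proves Theorem~\ref{fixed}.
\end{proof}

\subsection{The case of the hyperbolic plane}
\begin{proof}[Proof of Theorem~\ref{surf} for $\bbH^2$]
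Let $[x,x']=x_0x_0'-x_1x_1'-x_2x_2'$ and $\bbH^2=\{u:[u,u]=1,\ u_0>0\}$. Then $[u,u']$ is the hyperbolic cosine of the distance. Let $\chi_i\colon\bbR\to[0,1]$ be smooth, non-increasing, and zero for large arguments. Let $\Phi(z)$ be either $\prod\chi_i(z_i)$ or $\prod(1-\chi_i(z_i))-1$, so that $\partial_i\partial_j\Phi\ge0$ for $i\ne j$. Put $f(x,y)=\Phi(z)$ with $z_i=[x,\bfp_i]+[y,\bfq_i]$. As on the sphere, it suffices to prove that
$$
J_\bfp:=\int_{\bbH^2}f(u,0)\,du\ \ge\ J_\bfq:=\int_{\bbH^2}f(0,v)\,dv .
$$

On the product of the two closed future cones, $f$ has compact support. Let $U(r,s)=rs\iint f(ru,sv)\,du\,dv$. In the coordinates $x=ru$, the operator $\partial_0^2-\partial_1^2-\partial_2^2$ equals $r^{-1}\partial_r^2\,r-r^{-2}\Delta_{\bbH^2}$. Therefore
$$
U_{ss}-U_{rr}=rs\iint\sum_{i\ne j}\big([\bfq_i,\bfq_j]-[\bfp_i,\bfp_j]\big)\,\partial_i\partial_j\Phi\;du\,dv\ge0 .
$$
Let $m(x_0,\alpha,y_0,\beta)$ be the integral of $f$ over the polar angles of the circles $x_1^2+x_2^2=\alpha$ and $y_1^2+y_2^2=\beta$. It is smooth and even in $\sqrt\alpha$ and in $\sqrt\beta$, hence smooth for $\alpha,\beta\ge0$. We have
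$$
U(r,s)=\int_r^\infty\!\!\int_s^\infty m(x_0,x_0^2-r^2,y_0,y_0^2-s^2)\,dy_0\,dx_0 .
$$
Thus $U$ is smooth and compactly supported on the closed quadrant $r,s\ge0$, with $U_s(1,0)=-2\pi J_\bfp$ and $U_r(0,1)=-2\pi J_\bfq$.

The function $U_s-U_r$ is non-decreasing in the direction $(1,1)$ and eventually zero. So $U_s\le U_r$. The function $U_s+U_r$ is non-decreasing in the direction $(-1,1)$. Hence
$$
2U_s(1,0)\le(U_s+U_r)(1,0)\le(U_s+U_r)(0,1)\le2U_r(0,1),
$$
which gives $J_\bfp\ge J_\bfq$.
\end{proof}

\subsection{The case of equality}
Let $n=3$, and put
$$
\Omega=\{(x,y):|x|+|y|<1\},\qquad \Sigma=\{w: I(w)\text{ is slack}\}.
$$
By Corollary~\ref{edge}, $\Sigma$ is the union of the slack walls. A face of the diagram of dimension at most $2$ is dual to a polytope $L_I$ of dimension at least $4$. Such a face therefore lies in a slack wall.

\begin{proposition}\label{equality}
If \eqref{drift} is an equality, then $\Sigma\cap\overline\Omega$ is a finite subset of $\partial\Omega$.
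\end{proposition}
\begin{proof}
\emph{Step 1: a slack wall that meets $\Omega$ is contained in $\overline\Omega$.}
The right side of \eqref{asgeq} integrates $\Box f$ against a measure on $\partial\Omega$. This measure has a positive continuous density away from the two $2$-spheres $x=0$ and $y=0$.

Suppose a slack wall $W$ has points both in $\Omega$ and outside $\overline\Omega$. The two spheres cannot separate the $5$-dimensional relative interior of $W$. So this relative interior meets $\partial\Omega$ at a smooth point. It does so transversally, because the tangent hyperplanes of $\partial\Omega$ miss $\Omega$. Near that point, a standard mollification of $g$ at scale $\tau$ is at least $\mathrm{const}/\tau$ within distance $\tau/2$ of $W$. This part of $\partial\Omega$ has measure at least $\mathrm{const}\cdot\tau$. Letting $\tau\to0$, we see that \eqref{drift} is strict, a contradiction.

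\emph{Step 2: $\Sigma\cap\partial\Omega$ contains no segment.}
A segment in $\partial\Omega$ lies in $\{((1-t)u,tv):0\le t\le1\}$ for some $u,v\in S^2$. If it lies in $\Sigma$, we shorten it so that $0<t<1$ and $I(w)=I$ is constant on it. Let $w_1$ be one of its points. The vector $\nu=(u,v)$ is an outer normal of $\Omega$ at $w_1$.

The number $\ip v{\bfq_i}-\ip u{\bfp_i}$ is the same for all $i\in I$. Hence the orthogonal projection of $L_I$ to $u^\perp\times v^\perp$ preserves all $Q_{ij}$, and its fibers are parallel to $\nu$. By Corollary~\ref{edge} with $n=2$, the projected polytope has a slack edge. Let a non-zero vector $d\in u^\perp\times v^\perp$ expose it.

The face of $L_I$ exposed by $d$ is a segment or a polygon lying over this edge. It has an edge $e$, not parallel to $\nu$, that is exposed within it by a vector $d'$ with $\ip{d'}\nu<0$. The edge $e$ is slack, and its normal cone in $L_I$ contains $d$ and $d+\tau d'$ for small $\tau>0$. For small $\tau'>0$, the corresponding wall contains both $w_1+\tau'd\notin\overline\Omega$ and $w_1+\tau'(d+\tau d')\in\Omega$. This contradicts Step~1.

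\emph{Step 3: $\Sigma\cap\Omega=\emptyset$.}
Otherwise, by Step~1, some slack wall is a polytope in $\overline\Omega$. By Step~2, its $1$-faces meet $\Omega$, and the $1$-faces of the whole diagram meet $\partial\Omega$ in a finite set. Choose a hyperplane $\Pi$ that meets a $1$-face inside $\Omega$, but avoids this finite set and all vertices of the diagram. The induced subdivision of $\Pi$ has a vertex in $\Omega$ and no vertex on $\partial\Omega$. Each of its edges lies in a $2$-face, hence in a slack wall.

Among its vertices in $\Omega$, take one that maximizes a non-constant linear function on $\Pi$. The edges at this vertex positively span $\Pi$, so the function increases along one of them. By Step~1, that edge stays in $\overline\Omega$. It therefore ends at another vertex in $\Omega$, contradicting the maximality.

Finally, each slack wall meets $\overline\Omega$ in a convex subset of $\partial\Omega$. By Step~2, this subset has at most one point.
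\end{proof}

\section{Properties of the volume functions}\label{secvol}
We treat unions and intersections together by means of a sign $\epsilon$. For $\epsilon=1$, let $F_I(\bfz)$ be the volume of the union of the balls $B_n(\bfz_i,r_i)$, $i\in I$. For $\epsilon=-1$, let it be minus the volume of their intersection. In both cases $F_I$ is non-decreasing in $I$. Put
$$
H_I=F_I(\bfq)-F_I(\bfp).
$$
The subscript is omitted when $I=\{1,\dots,N\}$. Both \eqref{union} and \eqref{inter} now read $H\ge0$.

Write $r_i=r+\epsilon a_i$, and suppose that $|\bfz_i|\le A$, $|a_i|\le A$ and $r\ge4A$. Replacing the centers by $\epsilon\bfz_i$ does not change the volumes. The ball $B_n(\epsilon\bfz_i,r_i)$ contains the origin, and its radial function is
$$
\rho_i(u)=\epsilon\ip u{\bfz_i}+\sqrt{r_i^2-|\bfz_i|^2+\ip u{\bfz_i}^2}.
$$
Hence
\begin{equation}\label{radial}
F_I(\bfz)=\frac1n\int_{S^{n-1}}\max_{i\in I}\epsilon\rho_i^n\,d\sigma,\qquad
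\epsilon\rho_i(u)=\epsilon r+a_i+\ip u{\bfz_i}+O(A^2/r),
\end{equation}
and so
\begin{equation}\label{expand}
F(\bfz)=\epsilon\delta_nr^n+r^{n-1}\int_{S^{n-1}}\max_i\,(a_i+\ip u{\bfz_i})\,d\sigma+O(A^2r^{n-2}).
\end{equation}
The implied constants depend only on $n$. For $a_i=0$, the first two terms were found in~\cite{CapPach} for unions and in~\cite{Gor} for intersections.

\begin{proof}[Proof of Theorem~\ref{mainn}(a)]
Translate so that $\bfp_1=\bfq_1=0$. Take $r=r_1$ and $A=D$, and let $\lambda=(\eta/D^2)^n\le1$. By \eqref{expand} and Theorem~\ref{stab},
$$
r^{1-n}H\ge c\lambda D-C\max_i|a_i|-CD^2/r\ge\lambda D\,(c-2C/C_n).
$$
This is positive if $C_n$ is large enough.
\end{proof}

For part (b) we must handle small $\eta$, and there we can allow all radii.

\begin{proposition}\label{local}
Every configuration $\bfz$ in $\bbE^n$ has a neighborhood whose points can be joined to $\bfz$ by analytic motions in $\bbE^n$ along which every distance is monotone. Consequently, there is $\eta_0(\bfz)>0$ such that Conjecture~\ref{KP} holds whenever $\bfz\in\{\bfp,\bfq\}$ and $\eta<\eta_0$.
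\end{proposition}
\begin{proof}
We use Hironaka's resolution of singularities in the following form~\cite[Section~4]{BM}. For every non-zero polynomial $f$ on $\bbR^m$ there is a proper surjective analytic map $\varphi$ from a real analytic manifold to $\bbR^m$ such that, in suitable coordinates centered at any given point, $f\circ\varphi$ is a monomial times a non-vanishing analytic function.

Apply this to the product over $i<j$ of the polynomials
$$
f_{ij}(\bfz')=|\bfz'_i-\bfz'_j|^2-|\bfz_i-\bfz_j|^2 .
$$
Take such coordinates $\xi$ at a point of $\varphi^{-1}(\bfz)$. By unique factorization, each $f_{ij}\circ\varphi$ has the form $\xi^\alpha U(\xi)$ with $U(0)\ne0$. Moreover $|\alpha|\ge1$, because $f_{ij}(\bfz)=0$. For $\xi$ in a small ball, the derivative
$$
\frac d{dt}f_{ij}(\varphi(t\xi))=t^{|\alpha|-1}\xi^\alpha\big(|\alpha|\,U(t\xi)+t\ip\xi{\nabla U(t\xi)}\big)
$$
does not change sign on $[0,1]$. So $t\mapsto\varphi(t\xi)$ is a motion of the required kind. These small balls cover $\varphi^{-1}(\bfz)$. Since $\varphi$ is proper and surjective, their images cover a neighborhood of $\bfz$.

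By compactness, a configuration whose distances are close enough to those of $\bfz$ is congruent to one in this neighborhood. If it is an expansion or a contraction of $\bfz$, the motion is an analytic expansion in one of the two directions of time. The theorem of~\cite{BC} quoted in the introduction then applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainn}(b)]
Choose $D_0$ larger than the diameter of $\bfz$, and so large that a segment of length $D_0$ has mean width greater than $M_n[\bfz]+1$. If $\eta<\eta_0(\bfz)$, use Proposition~\ref{local}. If $\eta\ge\eta_0$ and $D\le D_0$, use part (a).

If $D>D_0$, then $\bfp=\bfz$. Keep only two balls whose centers in $\bfq$ are at distance $D$, and move them together to distance $D_0$. Neither operation increases $F$. By \eqref{expand}, the resulting value still exceeds $F(\bfz)$ if $r_0$ is large and $\delta$ is small, both depending only on $\bfz$.
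\end{proof}

\section{Voronoi decomposition}\label{secvor}
In this section we prove Theorem~\ref{main3} by induction on $N$. The case $N=1$ is trivial. Fix $\bfp$, $\bfq$ and $\epsilon$, and suppose that $H<0$ along a sequence of radii with $\min r_i\to\infty$. All statements below refer to sufficiently late terms of this sequence. By the induction hypothesis,
\begin{equation}\label{ind}
H_I\ge0\quad\text{for every non-empty proper subset } I\subset\{1,\dots,N\}.
\end{equation}

If $|r_i-r_j|\ge|\bfq_i-\bfq_j|$ for some $i\ne j$, then one of the two balls contains the other in both configurations. One of them can then be dropped, contrary to \eqref{ind}. So the points $\bfq_i$ are distinct, and the differences of the radii are bounded. After passing to a subsequence, we have
$$
r_i=r+\epsilon a_i+o(1),\qquad r\to\infty,
$$
with fixed numbers $a_i$. We use them in \eqref{psi}. By \eqref{expand} and $H<0$, inequality \eqref{drift} is an equality. Proposition~\ref{equality} gives
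$$
\Sigma\cap\overline\Omega=\{w_1,\dots,w_m\}\subset\partial\Omega .
$$

\subsection{Localization}
\begin{lemma}\label{loc}
We have $\dim L=6$, and there is $w_0\in\partial\Omega$ with $I(w_0)=\{1,\dots,N\}$.
\end{lemma}
\begin{proof}
As in~\cite{BC,WP,ABPR}, we pass to a motion in a larger space:
$$
\bfz_i(t)=\epsilon(\sqrt{1-t}\,\bfp_i,\sqrt t\,\bfq_i,0)\in\bbE^7,\qquad 0\le t\le1 .
$$
Let $G_I(s)$ be the analog of $H_I$ for $7$-dimensional balls with squared radii $r_i^2+s$, where $|s|\le1$. Adding two dimensions orthogonal to the centers replaces a volume $V(s)$ by $\pi\int_{-\infty}^sV$. Hence $G_I''(0)=\pi^2H_I$.

Put $P_i(X)=|X-\bfz_i(t)|^2-r_i^2$. The truncated Voronoi walls are
$$
W^I_{ij}(t,s)=\{X\in\bbE^7:\ \epsilon P_i(X)=\epsilon P_j(X)=\min_{k\in I}\epsilon P_k(X),\ P_i(X)\le s\}.
$$
The condition $H<0$ is open. So we may perturb the radii slightly and assume that, for all but finitely many $t$, the hyperplanes $P_i=P_j$ and $P_i=P_k$ are different for distinct $i,j,k$. Csik\'os's formula~\cite{Csikos98,Csikos01} (see also~\cite{BC}) then states that
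\begin{equation}\label{csikos}
G_I(s)=\sum_{i<j,\ i,j\in I}\ \int_0^1\frac{Q_{ij}}{2|\bfz_i(t)-\bfz_j(t)|}\,\Vol_6\big[W^I_{ij}(t,s)\big]\,dt .
\end{equation}

If $\dim L\le5$, the centers lie in a $5$-flat at each time. The volume of a wall is then $\pi$ times the integral in $s$ of the volume of its section by this flat. The latter is non-decreasing in $s$. So $G$ is convex and $H\ge0$, a contradiction. (This is the argument of~\cite{BC}.)

To a point $X=(X_1,X_2,X_3)\in\bbE^3\times\bbE^3\times\bbE^1$ assign $w=(\sqrt{1-t}\,X_1,\sqrt t\,X_2)/r$. If $X$ lies in one of the balls, then $|x|+|y|\le|X|/r\le1+o(1)$. Up to a term that does not depend on $i$,
$$
-\epsilon P_i(X)/2r=a_i+\ip w{\gamma_i}+o(1),
$$
uniformly in $X$ and $t$. By compactness, on the truncated walls with $Q_{ij}>0$ the point $w$ is within $o(1)$ of $\{w_1,\dots,w_m\}$, uniformly in $t$ and $s$.

Let $I_k=I(w_k)$. When $w$ is in a small fixed neighborhood of $w_k$, the indices outside $I_k$ play no role, so the truncated walls of the whole system coincide there with those of the subsystem $I_k$. The analog of $\Sigma$ for this subsystem is a cone with apex $w_k$ that agrees with $\Sigma$ near $w_k$. As $\overline\Omega$ is convex, this cone meets $\overline\Omega$ only at $w_k$. So the truncated walls of the subsystem with $Q_{ij}>0$ lie entirely over that neighborhood.

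Now \eqref{csikos} gives $G=\sum_kG_{I_k}$ on $[-1,1]$, and hence $H=\sum_kH_{I_k}$. By \eqref{ind}, some $I_k$ must be the whole index set.
\end{proof}

From now on, $I(w)$ is the set of indices that maximize $\ip{w-w_0}{\gamma_i}$. Since $\Sigma\cap\Omega=\emptyset$,
\begin{equation}\label{faces}
\text{every face of $L$ exposed by a vector pointing from $w_0$ into $\Omega$ is tight.}
\end{equation}
If $w_0$ were a smooth point of $\partial\Omega$, these vectors would fill an open half-space. One of them would expose a facet of $L$, and a $5$-dimensional polytope cannot be tight. So $w_0=(0,v)$ or $w_0=(u,0)$, with $u,v\in S^2$.

\subsection{The two remaining positions}
We introduce coordinates $(\xi,\zeta,\theta)\in\bbR^2\times\bbR\times\bbR^3$ for a point $(x,y)$. If $w_0=(0,v)$, then $\xi$ is the projection of $y$ to $v^\perp$, $\zeta=\ip yv$ and $\theta=x$. If $w_0=(u,0)$, then $\xi$ is the projection of $x$ to $u^\perp$, $\zeta=\ip xu$ and $\theta=y$. Let
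$$
R=|\xi|^2+\zeta^2-|\theta|^2,\qquad \cL=\{(0,\zeta,\theta):|\theta|\le\zeta\}.
$$
Then $Q=R$ in the first position and $Q=-R$ in the second. For $z\in\bbR^3$ put
$$
\nu_z=(0,1,z),\qquad h_z=R(\nu_z,\cdot)=\zeta-\ip z\theta .
$$
For $|z|=1$, the function $h_z$ is non-negative on $\cL$ and vanishes there only on the ray of $\nu_z$.

Let $P$ be the polygon obtained by projecting $L$ to the $\xi$-plane, and let $\xi_i$ be the projection of $\gamma_i$. By \eqref{faces}, the faces of $L$ exposed by the vectors $(b,-1,z)$ with $b\in\bbR^2$ and $|z|<1$ are tight. For a fixed $z$, their union is the set of points that minimize $h_z$ in their fiber over $P$.

The minimizer in each fiber is unique. Indeed, the difference $(0,\zeta,\theta)$ of two minimizers satisfies $\zeta=\ip z\theta$ and $|\zeta|=|\theta|$, so it is zero. The minimizer is therefore a vertex of the fiber that is locally constant in $z$, and hence independent of $z$. Denote it by $\Gamma(\xi)$.

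The \emph{cells} of $P$ are the domains of linearity of the convex function $\zeta\circ\Gamma$. We have shown the following.
\begin{itemize}
\item[(i)] $\Gamma$ maps each cell affinely onto a tight face of $L$.
\item[(ii)] $\gamma_i-\Gamma(\xi_i)\in\cL$ for every $i$.
\item[(iii)] $h_z\circ\Gamma$ is convex for $|z|\le1$. Equivalently, along any segment in $P$ the jumps of the derivative of $\Gamma$ lie in $\cL$.
\end{itemize}

\begin{lemma}\label{first}
The position $w_0=(0,v)$ is impossible.
\end{lemma}
\begin{proof}
Here $Q=R$. We first show that the set $A=\{i:\gamma_i=\Gamma(\xi_i)\}$ is tight, by a variant of Cauchy's arm lemma. For $i,j\in A$, let $\tau_1,\tau_2,\dots$ be the successive values of the derivative of $\Gamma$ along $[\xi_i,\xi_j]$. By (i), $Q(\tau_k)=0$. By (iii), $\tau_l-\tau_k\in\cL$ for $k<l$. Hence $2Q(\tau_k,\tau_l)=-Q(\tau_l-\tau_k)\le0$. As $\gamma_j-\gamma_i$ is a positive combination of the $\tau_k$, we get $Q_{ij}\le0$, that is, $Q_{ij}=0$.

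Next, every index $k$ belongs to $I((z,0))$ for some $z\in S^2$. Otherwise, by \eqref{radial}, dropping $k$ would not change $F(\bfp)$. Since it does not increase $F(\bfq)$, \eqref{ind} would give $H\ge0$.

For such a $z$, the point $\gamma_k$ minimizes $h_z$ on $L$. By (ii), $\gamma_k=\Gamma(\xi_k)+\mu\nu_z$ with $\mu\ge0$. Since $\Gamma(\xi_k)\in L_A$, for every $i\in A$ we have
$$
0\le Q_{ki}=2\mu\,(h_z(\gamma_k)-h_z(\gamma_i))\le0 .
$$
So $Q_{ki}=0$ for all $k$ and all $i\in A$. By \eqref{polar}, for $i,j\in A$ the vector $\gamma_i-\gamma_j$ is $Q$-orthogonal to $L-L$. As $\dim L=6$, it is zero. This is absurd, because $L_A$ projects onto $P$.
\end{proof}

So $w_0=(u,0)$ and $Q=-R$. For $z\in S^2$, the number $a_i+\ip z{\bfq_i}$ equals $-h_z(\gamma_i)$ up to a constant independent of $i$.

Call an edge or a vertex of a cell \emph{inner} if it is not contained in $\partial P$. Across an inner edge $e$, the normal derivative of $\Gamma$ jumps by a vector $j_e\in\cL\setminus\{0\}$. We say that $e$ has \emph{label} $z\in S^2$ if $j_e$ is a multiple of $\nu_z$. The function $h_z\circ\Gamma$ has a strict break along $e$ unless $z$ is the label of $e$.

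\begin{lemma}\label{labels}
\textup{(a)} The edges at an inner vertex all have labels, and these labels are equal.

\textup{(b)} Let $z\in S^2$, and let $h_z\circ\Gamma$ be constant on a segment $S\subset P$. If an inner edge $e$ meets the relative interior of $S$ and is not parallel to $S$, then $e$ has label $z$.
\end{lemma}
\begin{proof}
(a) Let $T(\alpha)=(\cos\alpha,\sin\alpha,T_0,T_1,T_2,T_3)$ be the derivative of $\Gamma$ at the vertex in the direction $(\cos\alpha,\sin\alpha)$. Then $T''+T$ is the sum of the point masses $j_e$ at the directions $\alpha_e$ of the edges. Consider the form
$$
\cA(f_1,f_2)=\int_0^{2\pi}(f_1f_2-f_1'f_2')\,d\alpha
$$
on periodic Lipschitz functions. Fourier expansion shows that its kernel contains $\cos$ and $\sin$, and that it has exactly one positive direction. By (i), $R(T)=R(T')=0$ almost everywhere. Hence $\cA(T_0,T_0)=\sum_{l=1}^3\cA(T_l,T_l)$.

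Since we are at a vertex of the graph of the convex function $\zeta\circ\Gamma$, we can subtract a combination of $\cos$ and $\sin$ from $T_0$ to get a positive function $f$. Write
$$
\sum_ef(\alpha_e)\,j_e=(0,0,\lambda_0,\lambda_1,\lambda_2,\lambda_3).
$$
Then $\lambda_l=\cA(f,T_l)$, and $\lambda_0=\cA(f,f)=\cA(T_0,T_0)$ is positive. The reverse Cauchy-Schwarz inequality gives $\lambda_l^2\ge\lambda_0\,\cA(T_l,T_l)$. Summing, we get $\lambda_1^2+\lambda_2^2+\lambda_3^2\ge\lambda_0^2$. A positive combination of non-zero vectors of $\cL$ can satisfy this only if they all lie on one boundary ray of $\cL$.

(b) Take a short piece of $S$ around the common point, and translate it slightly along $e$. The derivatives of $h_z\circ\Gamma$ along it at its two ends remain zero. By convexity, the function is constant on the translate, which crosses $e$. So there is no break along $e$.
\end{proof}

\begin{lemma}\label{split}
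The index set is a union of two proper subsets $J_1,J_2$, such that $J_0=J_1\cap J_2$ is non-empty and tight, and the following holds for every $z\in S^2$:
\begin{itemize}
\item[$(*)$] for $l=1$ or for $l=2$, all indices that minimize $h_z(\gamma_i)$ over $J_l$ belong to $J_0$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Case 1: $\lambda=\gamma_k-\Gamma(\xi_k)\ne0$ for some $k$.}
Write $\Gamma(\xi_k)=\sum c_i\gamma_i$, a convex combination of vertices of a tight face with $c_i>0$. Then $0\le\sum c_iQ_{ki}=-R(\lambda)$. By (ii), $\lambda=\mu\nu_v$ for some $\mu>0$ and $v\in S^2$. For every vertex $\gamma_i$ of a face lying over a cell that contains $\xi_k$,
$$
0\le Q_{ki}=2\mu\,\big(h_v(\gamma_i)-h_v(\Gamma(\xi_k))\big).
$$
So $\xi_k$ is a local, and hence a global, minimum of $h_v\circ\Gamma$. Therefore $\gamma_k$ and $\Gamma(\xi_k)$ both minimize $h_v$ on $L$.

Let $J_2$ be the set of all indices minimizing $h_v$. It equals $I(w)$ for $w$ in the open segment from $w_0$ to $(0,v)$. This segment lies in $\partial\Omega$, so $J_2$ is tight, and in particular proper. Let $J_1$ consist of all indices except $k$. For $z=v$, condition $(*)$ holds with $l=1$. For $z\ne v$ it holds with $l=2$, because $h_z(\gamma_k)>h_z(\Gamma(\xi_k))$ and $\Gamma(\xi_k)\in L_{J_0}$.

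In the remaining cases $\gamma_i=\Gamma(\xi_i)$ for all $i$. We will write $P=P_1\cup P_2$, where each $P_l$ is a union of cells, and put $J_l=\{i:\xi_i\in P_l\}$. If $(*)$ fails for some $z$, then $h_z\circ\Gamma$ has a local minimum in $P_1\setminus P_2$ and another in $P_2\setminus P_1$. By convexity, it is then constant on the segment $S$ joining them.

\emph{Case 2: some inner edge $e$ has no label.}
By Lemma~\ref{labels}(a), both ends of $e$ lie on $\partial P$. Let $P_1,P_2$ be the two polygons into which $e$ cuts $P$. A segment $S$ as above would cross $e$, contrary to Lemma~\ref{labels}(b).

\emph{Case 3: all inner edges have labels.}
If there were at most one label $v$, then $\Gamma$ would be an affine map plus a scalar function times $\nu_v$. This would give $\dim L\le3$. So there are at least two labels. As the cells are connected through inner edges, some cell $K$ has two edges with different labels $v\ne v'$.

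Radial projection from an interior point of $K$ matches the components of $P\setminus K$ with the components of $\partial K\setminus\partial P$. By Lemma~\ref{labels}(a), the edges in one component of $\partial K\setminus\partial P$ have a common label. We assign it to the corresponding component of $P\setminus K$. Let $P_1$ be the union of $K$ and the components labeled $v$. Let $P_2$ be the union of $K$ and the other components.

A segment $S$ as above joins two components with different labels. Starting from either end, let $b$ be its first point in $K$. There is an inner edge through $b$ that is not parallel to $S$ and carries the label of the component just left. This is clear if $b$ is not a vertex. If $b$ is an inner vertex, it follows from Lemma~\ref{labels}(a). If $b\in\partial P$, then $S\subset\partial P$, and the edge of $K$ at $b$ that borders the component will do. By Lemma~\ref{labels}(b), both components have label $z$, a contradiction.

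In Cases 2 and 3 the sets $J_1,J_2$ are proper, and $J_0$ is tight by (i).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main3}]
We finish with a gluing argument of the kind used in~\cite{GorCentral,CsH}. For either configuration, let $f_l=\max_{i\in J_l}\epsilon\rho_i^3$, $l=0,1,2$, in the notation of \eqref{radial}. Then
$$
\max(f_1,f_2)=f_1+f_2-\min(f_1,f_2)\le f_1+f_2-f_0 .
$$
For the configuration $\bfq$, condition $(*)$, estimate \eqref{radial} and the compactness of $S^2$ show that $\min(f_1,f_2)=f_0$ everywhere once $r$ is large. Hence
\begin{align*}
F(\bfp)&\le F_{J_1}(\bfp)+F_{J_2}(\bfp)-F_{J_0}(\bfp),\\
F(\bfq)&=F_{J_1}(\bfq)+F_{J_2}(\bfq)-F_{J_0}(\bfq).
\end{align*}
Since $J_0$ is tight, $H_{J_0}=0$. By \eqref{ind}, $H\ge H_{J_1}+H_{J_2}\ge0$. This contradicts the assumption $H<0$ and completes the induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexander}
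R.~Alexander.
\newblock Lipschitzian mappings and total mean curvature of polyhedral surfaces.~I.
\newblock {\em Trans. Amer. Math. Soc.}, 288:661--678, 1985.

\bibitem{ABPR}
A.~Arman, A.~Bondarenko, A.~Prymak, and D.~Radchenko.
\newblock The Kneser--Poulsen conjecture for $d+5$ balls and uniform contractions.
\newblock arXiv:2611.41086, 2026.

\bibitem{Asg}
L.~\'Asgeirsson.
\newblock \"Uber eine Mittelwertseigenschaft von L\"osungen homogener linearer partieller Differentialgleichungen 2.~Ordnung mit konstanten Koeffizienten.
\newblock {\em Math. Ann.}, 113:321--346, 1937.

\bibitem{BC}
K.~Bezdek and R.~Connelly.
\newblock Pushing disks apart---the Kneser-Poulsen conjecture in the plane.
\newblock {\em J. Reine Angew. Math.}, 553:221--236, 2002.

\bibitem{BM}
E.~Bierstone and P.~D. Milman.
\newblock Semianalytic and subanalytic sets.
\newblock {\em Publ. Math. IH\'ES}, 67:5--42, 1988.

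\bibitem{CapPach}
V.~Capoyleas and J.~Pach.
\newblock On the perimeter of a point set in the plane.
\newblock In {\em Discrete and computational geometry}, DIMACS Ser.~6, pages 67--76. Amer. Math. Soc., 1991.

\bibitem{Csikos98}
B.~Csik\'os.
\newblock On the volume of the union of balls.
\newblock {\em Discrete Comput. Geom.}, 20:449--461, 1998.

\bibitem{Csikos01}
B.~Csik\'os.
\newblock On the volume of flowers in space forms.
\newblock {\em Geom. Dedicata}, 86:59--79, 2001.

\bibitem{CsH}
B.~Csik\'os and M.~Horv\'ath.
\newblock Two Kneser--Poulsen-type inequalities in planes of constant curvature.
\newblock arXiv:1711.03352, 2017.

\bibitem{Gor}
I.~Gorbovickis.
\newblock Strict Kneser-Poulsen conjecture for large radii.
\newblock arXiv:1006.0531, 2010.

\bibitem{GorCentral}
I.~Gorbovickis.
\newblock The central set and its application to the Kneser--Poulsen conjecture.
\newblock {\em Discrete Comput. Geom.}, 59:784--801, 2018.

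\bibitem{KleeWagon}
V.~Klee and S.~Wagon.
\newblock {\em Old and new unsolved problems in plane geometry and number theory}.
\newblock Mathematical Association of America, 1991.

\bibitem{Kneser}
M.~Kneser.
\newblock Einige Bemerkungen \"uber das Minkowskische Fl\"achenmass.
\newblock {\em Arch. Math.}, 6:382--390, 1955.

\bibitem{Poulsen}
E.~T. Poulsen.
\newblock Problem 10.
\newblock {\em Math. Scand.}, 2:346, 1954.

\bibitem{Slepian}
D.~Slepian.
\newblock The one-sided barrier problem for Gaussian noise.
\newblock {\em Bell System Tech. J.}, 41:463--501, 1962.

\bibitem{Sudakov}
V.~N. Sudakov.
\newblock Gaussian random processes, and measures of solid angles in Hilbert space.
\newblock {\em Dokl. Akad. Nauk SSSR}, 197:43--45, 1971.

\bibitem{WP}
P.~Wu and Q.~Peng.
\newblock The Kneser--Poulsen volume inequalities for $d+4$ balls.
\newblock arXiv:2612.00056, 2026.

\end{thebibliography}

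\end{document}
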